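\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Counting the Transformations with a Given Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every positive integer $n$ we construct a mixing probability-preserving transformation whose Koopman operator is shared by exactly $n$ transformations, up to isomorphism. This disproves the conjecture that a spectral isomorphism class contains either one or uncountably many isomorphism classes. For $n=1$ it gives a mixing transformation that is determined by its spectrum. The examples come from an analogue of the Halmos--von Neumann theorem for a family of continuous spectra. In infinite measure we show that the count is always the continuum. In particular, an irrational rotation with an infinite nonatomic ergodic invariant measure is spectrally isomorphic to a continuum of pairwise non-isomorphic weakly mixing transformations.
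\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Halmos and von Neumann \cite{HvN42}, an ergodic probability-preserving transformation with discrete spectrum is a rotation on a compact group, and its Koopman operator determines it up to isomorphism. For an ergodic measure-preserving $T$, let $\mathcal N(T)$ be the number of isomorphism classes of ergodic measure-preserving transformations whose Koopman operator is unitarily equivalent to that of $T$. Thus $\mathcal N(T)=1$ for an irrational rotation with Lebesgue measure. For a Bernoulli shift, entropy shows that $\mathcal N(T)=2^{\aleph_0}$.

Foia\c{s} and Str\u{a}til\u{a} \cite{FS68} proved that an ergodic stationary process is Gaussian if its spectral measure is continuous and carried by a Kronecker set. This gives weakly mixing transformations with $\mathcal N(T)=1$, which are rigid, like rotations. Lema\'nczyk, Parreau and Thouvenot \cite{LPT00} studied their joinings and factors, and Parreau \cite{Pa22} extended the theorem of \cite{FS68} to independent Helson sets. A Helson set carries no probability measure whose Fourier coefficients tend to zero, so these Gaussian systems are not mixing. To our knowledge no mixing transformation with $\mathcal N(T)=1$ has been found before. Concerning the other values, Kanigowski and Lema\'nczyk \cite[Section 2.2]{KL20} record the old conjecture that $\mathcal N(T)$ is always either $1$ or uncountable.

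In infinite measure, Drillick, Espinosa-Dominguez, Jones-Baro, Leng, Mandelshtam and Silva \cite{DEJLMS} constructed rank-one invariant measures for irrational rotations, and asked which properties of the rotation with Lebesgue measure persist. They showed that rigidity can be lost, and Danilenko and Vieprik \cite{DV21} obtained examples of zero type. The property we follow here is that of being determined by the spectrum. We ask whether it is compatible with mixing, whether it can fail by only a finite amount, and whether it survives in infinite measure.

We answer all three questions. Theorem \ref{main} shows that every positive integer is the value of $\mathcal N(T)$ for some mixing $T$, so the conjecture is false. To obtain an upper bound for $\mathcal N(T)$ one has to recover a transformation about which nothing is known except its spectrum. Theorem \ref{recon} does this for a family of continuous spectra: the transformation is the quotient of a Gaussian system by a compact group. In our examples the group is a subgroup of $U(d)$. Its conjugacy class is a complete isomorphism invariant, while the spectrum remembers exactly the distribution of its trace. Theorem \ref{infinite} shows that in infinite measure $\mathcal N(T)=2^{\aleph_0}$ without exception. It also shows that the $L^2$ spectrum then never forces the existence of a nontrivial $L^\infty$ eigenvalue; see Aaronson and Nadkarni \cite{AN87} for relations between the two.

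Several ideas come from earlier work. The set in Section \ref{construction} is a variant of Rudin's independent set of multiplicity \cite{Ru60}. The fact that spectra add under multiplication goes back to Foia\c{s} \cite{Fo64}, and moments are used to prove Gaussianity in \cite{FS68,Pa22}. The argument of Section \ref{factors} is that of \cite{LPT00}. Theorem \ref{recon} is modelled on the recovery of a group from a tensor category by Doplicher and Roberts \cite{DR89}, with the growth condition of Deligne \cite{De02}. The separation of large and small singular values in its proof was suggested by Aldous's theorem on rotatable arrays \cite{Al81}. None of these last three results is used in the proof. Different groups with the same dimensions of invariants are a familiar source of isospectral objects \cite{Su85,LP90}. Finally, the proof of Lemma \ref{flat} adapts OpenAI's construction of flat Littlewood polynomials \cite{OA26a,OA26b}.

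\section{Preliminaries}

All measure spaces are standard and all transformations are invertible and measure-preserving. The measures are probabilities until Section \ref{infsec}. We write $\bt=\br/\bz$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta\in\bt$ to $0$.

\subsection{Spectra}
The \textbf{Koopman operator} of $(X,\mu,T)$ is $U_Tf=f\circ T$ on $L^2(\mu)$. Two transformations are \textbf{spectrally isomorphic} if their Koopman operators are unitarily equivalent. The spectral measure $\s_f$ is defined by $\langle U_T^tf,f\rangle=\int e(t\theta)\,d\s_f(\theta)$. For a Borel set $Q\subset\bt$, let $H(Q)$ be the space of $f$ such that $\s_f$ is carried by $Q$. A measure on $\bt$ is \textbf{Rajchman} if its Fourier coefficients tend to zero. Such a measure is continuous.

\subsection{Gaussian Systems}
A \textbf{Gaussian space} is a closed complex subspace $V$ of $L^2(\mu)$ whose elements are complex Gaussian variables with rotation-invariant laws. The joint law of these variables is determined by the inner product. The $L^2$ space of the $\s$-algebra generated by $V$ has the chaos decomposition
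\begin{equation}\label{fock}
\bigoplus_{a,b\ge0}V^{\odot a}\otimes\overline V^{\odot b},
\end{equation}
where $\odot$ denotes symmetric tensor powers; see \cite{Ja97}. A unitary operator on a separable Hilbert space $V$ therefore defines a \textbf{Gaussian system} $G(V)$, unique up to isomorphism. It is weakly mixing if the operator has continuous spectrum, and mixing if its spectral measures are Rajchman. A compact group $K$ of unitaries commuting with the operator acts on $G(V)$, and $G(V)/K$ denotes the factor formed by the $K$-invariant sets.

\subsection{Two Quoted Results}
Let $du$ be Haar probability measure on $\{u\in\bc^N:|u_i|=1\}$. A Laurent polynomial $P(u)=\sum c_ku^k$ has \textbf{degree} at most $n$ if $c_k=0$ whenever $|k|=\sum|k_i|>n$. Hypercontractivity of the Poisson semigroup on the circle \cite{We80}, applied in each variable, gives for such $P$
\begin{equation}\label{hyper}
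\|P\|_p\le(p-1)^{n/2}\|P\|_2\qquad(2\le p<\infty).
\end{equation}

\begin{thm}[Veech \cite{Ve82}; see also \cite{dJR87}]\label{veech}
Let $\mathcal F$ be a factor of an ergodic transformation $T$. Suppose that almost every ergodic component of the relatively independent self-joining over $\mathcal F$ is the graph of an automorphism commuting with $T$. Then $\mathcal F$ is the $\s$-algebra of invariant sets of a compact group of automorphisms commuting with $T$.
\end{thm}

\section{Survey of results}

Our main result is the following.

\begin{thm}\label{main}
For every integer $n\ge1$ there is a mixing probability-preserving transformation $T$ with $\mathcal N(T)=n$.
\end{thm}

In Section \ref{construction} we define \emph{sparse} compact subsets of $\bt$ and show that some of them carry Rajchman measures. Let $\s$ be any continuous probability measure on a sparse set $\Lambda$. For $a,b\ge0$, let $\s_{a,b}$ be the law of
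\begin{equation}\label{sum}
\theta_1+\dots+\theta_a-\phi_1-\dots-\phi_b,
\end{equation}
where the terms are independent with law $\s$.

\begin{thm}\label{recon}
Let $T$ be ergodic, with maximal spectral type absolutely continuous with respect to $\sum2^{-a-b}\s_{a,b}$. Suppose there is a constant $D$ such that, for all $a,b$, the spectral multiplicity of $T$ is at most $D^{a+b}$ at $\s_{a,b}$-almost every point. Then $T$ is isomorphic to some $G(V)/K$, where the spectral type of $V$ is absolutely continuous with respect to $\s$.
\end{thm}

For a closed subgroup $K$ of $U(d)$, put
\[
T_K=G\big(L^2(\s)\otimes\bc^d\big)/K.
\]
Here the operator is multiplication by $e(\theta)$, and $K$ acts on $\bc^d$. The \textbf{trace distribution} of $K$ is the image of its Haar probability measure under the trace.

\begin{thm}\label{class}
Let $K$ be a closed subgroup of $U(d)$.
\begin{enumerate}
\item A probability-preserving transformation is spectrally isomorphic to $T_K$ if and only if it is isomorphic to $T_{K'}$ for a closed subgroup $K'\subset U(d)$ with the same trace distribution as $K$.
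\item For a closed subgroup $K'\subset U(d)$, the transformations $T_K$ and $T_{K'}$ are isomorphic if and only if $K$ and $K'$ are conjugate in $U(d)$.
\end{enumerate}
\end{thm}

As in \cite{DEJLMS}, an infinite measure-preserving transformation is \textbf{weakly mixing} if its only $L^\infty$ eigenfunctions are the constants. In infinite measure we allow isomorphisms to multiply the measure by a constant.

\begin{thm}\label{infinite}
Let $T$ be an ergodic transformation of an infinite, $\s$-finite, nonatomic measure space. Then there is a continuum of pairwise non-isomorphic, weakly mixing, infinite measure-preserving transformations that are spectrally isomorphic to $T$. If $T$ is rank-one, they can be chosen rank-one.
\end{thm}

This applies to all the infinite rank-one measures on the circle in \cite{DEJLMS,DV21}.

Section \ref{moments} shows that functions with spectrum in finite sums of $\pm\Lambda$ have all moments, and extends the Foia\c{s}--Str\u{a}til\u{a} theorem to sparse sets. Section \ref{factors} describes the factors of the resulting Gaussian systems. Theorem \ref{recon} is proved in Section \ref{reconsec}, and Theorems \ref{class} and \ref{main} in Section \ref{count}. Section \ref{infsec} proves Theorem \ref{infinite} and can be read independently.

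\section{The construction}\label{construction}

\begin{defn}
A nonempty set $\Lambda\subset\bt$ is \textbf{sparse} if it is the intersection of a decreasing sequence $(\Lambda_j)_{j\ge2}$ of the following kind. The set $\Lambda_j$ is a union of $N_j$ disjoint closed arcs of radius $\delta_j$, with centers $\theta_{j,i}$. There are numbers $\gamma_j\in(0,1/2]$ such that $\gamma_j\to0$, $\delta_j/\gamma_j\to0$, and
\begin{equation}\label{gap}
\Big\|\sum_ik_i\theta_{j,i}\Big\|\ge\gamma_j\qquad\text{for all }k\in\bz^{N_j}\text{ with }0<|k|\le j.
\end{equation}
\end{defn}

\begin{prop}\label{exist}
Some sparse set carries a Rajchman probability measure.
\end{prop}

\begin{proof}
We construct $\Lambda_j$ together with a smooth probability density $\rho_j$ supported in the middle halves of its arcs. Start with $\rho_1=1$, and fix a smooth probability density $\varphi$ on $\br$ supported in $[-1/2,1/2]$.

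Given $\rho_{j-1}$, choose $N$ independent points $\theta_{j,i}$ with that density. Put $\gamma_j=N^{-j-1}$ and $\delta_j=N^{-j-2}$. There are at most $(2N+1)^j$ vectors in \eqref{gap}, and each violates the inequality with probability at most $2\gamma_j\|\rho_{j-1}\|_\infty$. So \eqref{gap} holds with probability tending to $1$ as $N\to\infty$. Let $\nu$ be the empirical measure of the points. By Hoeffding's inequality, with probability tending to $1$ we also have
\[
|\widehat\nu(t)-\widehat\rho_{j-1}(t)|\le N^{-1/3}\qquad\text{for all integers }|t|\le\delta_j^{-2}.
\]
Fix points with both properties, and let $\rho_j$ be the convolution of $\nu$ with $\delta_j^{-1}\varphi(\cdot/\delta_j)$. Then $|\widehat\rho_j(t)-\widehat\rho_{j-1}(t)|$ is at most $N^{-1/3}+|\widehat\rho_{j-1}(t)|\,|\widehat\varphi(\delta_jt)-1|$ for $|t|\le\delta_j^{-2}$, and at most $|\widehat\varphi(\delta_jt)|+|\widehat\rho_{j-1}(t)|$ otherwise. For large $N$ both bounds are below $2^{-j}$, uniformly in $t$. For large $N$ the new arcs are also disjoint and contained in the old ones. Choose such an $N=N_j\ge j$.

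The sequences $\widehat\rho_j$ vanish at infinity and converge uniformly. Their limit is the Fourier transform of a Rajchman probability measure carried by $\bigcap\Lambda_j$.
\end{proof}

Until Section \ref{infsec}, $\Lambda$ is a fixed sparse set and $\s$ is a continuous probability measure on it. We discard arcs that miss $\Lambda$, and call the intersections of $\Lambda$ with the remaining arcs of $\Lambda_j$ the \textbf{$j$-cells}. They form a refining sequence of partitions of $\Lambda$ into compact sets, with mesh tending to zero.

The set $\Lambda$ is independent over $\bz$. Indeed, a relation with coefficient vector $k\ne0$ among distinct points of $\Lambda$ would give $\gamma_j\le|k|\delta_j$ for all large $j$. Hence the group $\Gamma$ generated by $\Lambda$ is free abelian with basis $\Lambda$. Let
\[
\deg_j:\Gamma\to\bz^{N_j}
\]
be the homomorphism that sends the points of the $i$th $j$-cell to the $i$th basis vector. It factors through $\deg_{j+1}$, and the kernels decrease to $\{0\}$. Let $\Gamma_n$ be the compact set of sums of at most $n$ elements of $\Lambda\cup-\Lambda$. Each set $\Gamma_n\cap\deg_j^{-1}(k)$ is a finite union of signed sums of cells, so it is compact. It is empty if $|k|>n$.

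On tuples with distinct entries, the sum \eqref{sum} determines $a$, $b$ and the sets $\{\theta_i\}$, $\{\phi_i\}$. In particular the measures $\s_{a,b}$ are mutually singular. Suppose $V=\int^\oplus V_\theta\,d\s(\theta)$, with $K$ acting in the fibers. By \eqref{fock}, the spectral type of $G(V)/K$ is absolutely continuous with respect to $\sum2^{-a-b}\s_{a,b}$, and its multiplicity at the point \eqref{sum} is almost everywhere
\begin{equation}\label{mult}
\dim\big(V_{\theta_1}\otimes\dots\otimes V_{\theta_a}\otimes\overline{V_{\phi_1}}\otimes\dots\otimes\overline{V_{\phi_b}}\big)^K.
\end{equation}
For $T_K$ this is the constant
\begin{equation}\label{multK}
\int_K(\tr g)^a\,(\overline{\tr g})^b\,dg\le d^{a+b}.
\end{equation}

\section{Moments}\label{moments}

Let $(X,\mu,T)$ be any ergodic system, write $U=U_T$, and put $\mathcal A=\bigcup_nH(\Gamma_n)$. For $f\in\mathcal A$, let $f_{j,k}$ be the projection of $f$ onto $H(\deg_j^{-1}(k))$, and set
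\[
f^{[j]}(x,u)=\sum_{k\in\bz^{N_j}}f_{j,k}(x)\,u^k.
\]
If $f\in H(\Gamma_n)$, this is a Laurent polynomial in $u$ of degree at most $n$.

We compare $f^{[j]}$ with the values of $f$ along an orbit. For $t\in\bz$ put
\[
u_j(t)=\big(e(t\theta_{j,i})\big)_{i\le N_j},\qquad
w_j(t)=\gamma_j\Big(\frac{\sin\pi\gamma_jt}{\pi\gamma_jt}\Big)^2,
\]
with $w_j(0)=\gamma_j$. Then $w_j$ is a probability on $\bz$ with Fourier transform $(1-\|\theta\|/\gamma_j)_+$, and $\sum_t|w_j(t+1)-w_j(t)|\to0$. By \eqref{gap},
\begin{equation}\label{design}
\sum_tw_j(t)P(u_j(t))=\int P\,du\qquad\text{if $P$ has degree at most }j.
\end{equation}
A point of $\Gamma_n\cap\deg_j^{-1}(k)$ lies within $n\delta_j$ of $\sum k_i\theta_{j,i}$. Thus for $f\in H(\Gamma_n)$ the spectral theorem gives
\begin{equation}\label{shadow}
\sum_tw_j(t)\big\|U^tf-f^{[j]}(\cdot,u_j(t))\big\|_2^2
\le\|f\|_2^2\sum_tw_j(t)\min\{4,(2\pi n\delta_jt)^2\}\longrightarrow0.
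\end{equation}
The limit is zero because the laws of $\gamma_jt$ under $w_j$ are tight and $\delta_j/\gamma_j\to0$.

\begin{lemma}\label{algebra}
Let $2\le p<\infty$.
\begin{enumerate}
\item There is a constant $C_{n,p}$ such that $\|f\|_p\le C_{n,p}\|f\|_2$ for all $f\in H(\Gamma_n)$.
\item The space $\mathcal A$ is closed under products and complex conjugation, and $f\mapsto f^{[j]}$ respects both operations. Moreover $\int f\,d\mu=\iint f^{[j]}\,du\,d\mu$.
\item For $f\in\mathcal A$, the functions $\int f^{[j]}(\cdot,u)\,du$ converge in $L^p$ to the constant $\int f\,d\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\|f\|_2=1$ and that $p$ is an even integer. By ergodicity and the spectral theorem, $\sum_tw_j(t)U^th\to\int h\,d\mu$ in $L^2$ for $h\in L^2$, and hence in $L^1$ for $h\in L^1$. Take $h=|f|^2$. Together with \eqref{design} and \eqref{shadow}, this shows that $\int|f^{[j]}(\cdot,u)|^2du\to1$ in $L^1$. So the set $X_j$ where this integral is at most $4$ has measure tending to $1$.

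On $(X\times\bz,\mu\times w_j)$ the variable $f(T^tx)$ has the law of $f$. By \eqref{shadow}, the variables $1_{X_j}(x)f^{[j]}(x,u_j(t))$ therefore converge in law to $f$. For $j\ge pn$ their $L^p$ norms are at most $2(p-1)^{n/2}$, by \eqref{design} and \eqref{hyper}. The same bound follows for $f$.

(2) Let $Q,Q'\subset\Gamma_n$ be compact, $f\in H(Q)$ and $g\in H(Q')$. By (1), $fg\in L^2$. We claim that $fg\in H(Q+Q')$. Let $Q''$ be compact and disjoint from $Q+Q'$, and let $h\in H(Q'')$. The bounded function
\[
(t_1,t_2,t_3)\mapsto\int U^{t_1}f\cdot U^{t_2}g\cdot\overline{U^{t_3}h}\,d\mu
\]
is the Fourier transform of a distribution on $\bt^3$ supported in $Q\times Q'\times(-Q'')$. The function is invariant under adding $(1,1,1)$, so the distribution is also supported where the coordinates sum to zero. These two sets are disjoint. Hence $\langle fg,h\rangle=0$, which proves the claim. Applied to the pieces $f_{j,k}$ and $g_{j,k'}$, it gives $(fg)^{[j]}=f^{[j]}g^{[j]}$. Conjugation reflects spectral measures, and $\int f_{j,k}\,d\mu=0$ for $k\neq0$. This proves the remaining assertions.

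(3) The function in question is $f_{j,0}$. The kernels of $\deg_j$ decrease to $\{0\}$, so $f_{j,0}\to\int f\,d\mu$ in $L^2$. Now apply (1).
\end{proof}

\begin{prop}\label{gauss}
In any ergodic system, the functions in $H(\Lambda)$ with continuous spectral measure form a Gaussian space.
\end{prop}

\begin{proof}
For such an $f$ we have $f^{[j]}=\sum_iz_iu_i$, where $z_i$ is the projection of $f$ corresponding to the $i$th $j$-cell. Lemma \ref{algebra}(2) gives $\int f^a\bar f^b\,d\mu=0$ for $a\ne b$. For $a\ge2$, expand the following two expressions and note that the terms with distinct indices agree:
\[
\Big|\int\Big|\sum_iz_iu_i\Big|^{2a}du-a!\Big(\sum_i|z_i|^2\Big)^a\Big|
\le C_a\Big(\sum_i|z_i|^4\Big)\Big(\sum_i|z_i|^2\Big)^{a-2}.
\]
By Lemma \ref{algebra}(3) applied to $|f|^2$, the sum $\sum|z_i|^2$ tends to $\|f\|_2^2$ in every $L^p$, $p<\infty$. By Lemma \ref{algebra}(1), the $L^2$ norm of $\sum|z_i|^4$ is at most $C\sum\|z_i\|_2^4$, which tends to zero since $\s_f$ is continuous. Therefore $\int|f|^{2a}d\mu=a!\|f\|_2^{2a}$. These are the moments of a rotation-invariant complex Gaussian law, and they determine it.
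\end{proof}

\section{Factors of the Gaussian Systems}\label{factors}

Let $V$ be a Gaussian space and $V_0$ a closed subspace. By \eqref{fock}, an $L^2$ function of $V$ is measurable with respect to $V_0$ exactly when the slices of each of its chaos components lie in $V_0$ or $\overline{V_0}$. Here a slice of a tensor is obtained by contracting all but one of its indices with arbitrary vectors. Consequently, for each factor $\mathcal F$ of $G(V)$ there is a smallest closed subspace of $V$ with respect to which $\mathcal F$ is measurable. This subspace is invariant, and it does not change if $V$ is enlarged. We call it the \textbf{cover} of $\mathcal F$.

\begin{lemma}\label{cover}
Let $V$ and $V'$ have spectral types absolutely continuous with respect to $\s$. Let $\mathcal F$ and $\mathcal F'$ be factors of $G(V)$ and $G(V')$ whose covers are $V$ and $V'$.
\begin{enumerate}
\item Every isomorphism from $\mathcal F$ to $\mathcal F'$ is induced by an intertwining unitary from $V$ to $V'$.
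\item The factor $\mathcal F$ is of the form $G(V)/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an ergodic joining of $G(V)$ and $G(V')$ that identifies $\mathcal F$ with $\mathcal F'$ by the given isomorphism. Almost every ergodic component of the relatively independent joining is of this kind. By Proposition \ref{gauss}, the copies of $V$ and $V'$ in the joining lie in a common Gaussian space. They are covers of the same factor, so they coincide. The joining is therefore the graph of an isomorphism induced by an intertwining unitary. This proves (1).

Taking $\mathcal F'=\mathcal F$ and the identity map verifies the hypothesis of Theorem \ref{veech}. The resulting compact group fixes $\mathcal F$, so by the same argument its elements are induced by unitaries of $V$. This proves (2).
\end{proof}

\section{Recovering $T$ from Its Spectrum}\label{reconsec}

Throughout this section $(X,\mu,T)$ satisfies the hypotheses of Theorem \ref{recon}. A \textbf{box} is a set
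\[
Q=\epsilon_1B_1+\dots+\epsilon_nB_n,
\]
where $n\ge1$, $\epsilon_r=\pm1$, and the $B_r$ are distinct cells of the same stage. By independence we may identify $Q$ with $B_1\times\dots\times B_n$. Spectral measures of functions in $H(Q)$ are then absolutely continuous with respect to $\s^n$. The countably many boxes cover almost every point for each $\s_{a,b}$ with $a+b\ge1$. So the spaces $H(Q)$ span the functions of mean zero.

Fix a box with $n\ge2$. For $f\in H(Q)$ and large $j$,
\[
f^{[j]}(x,u)=\sum_{i_1,\dots,i_n}F_j(x)_{i_1\dots i_n}\,u_{i_1}^{\epsilon_1}\cdots u_{i_n}^{\epsilon_n},
\]
where $i_r$ runs over the $j$-cells in $B_r$. We will show that the tensor $F_j(x)$ is close to one of bounded rank. Along an orbit, $f$ is then close to a polynomial in a bounded number of functions with frequencies near $\pm\Lambda$.

Regard $F_j(x)$ as a matrix $M_jf(x)$, with rows indexed by $i_1$ and columns by $(i_2,\dots,i_n)$. We use the operator norm, the Hilbert--Schmidt norm, and the norm $\|M\|_{(4)}=(\tr(MM^*)^2)^{1/4}$. We have $\int\|M_jf\|_\HS^2\,d\mu=\|f\|_2^2$, and Lemma \ref{algebra}(3) gives
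\begin{equation}\label{hs}
\|M_jf\|_\HS^2\longrightarrow\|f\|_2^2\qquad\text{in $L^p(\mu)$ for every }p<\infty.
\end{equation}
Define
\[
q(f)=\limsup_{j\to\infty}\Big(\int\|M_jf\|_\op^2\,d\mu\Big)^{1/2}.
\]
This is a $U$-invariant seminorm on $H(Q)$ with $q(f)\le\|f\|_2$. In particular it is weakly lower semicontinuous. The next lemma is the only place where the bound on the multiplicities is used.

\begin{lemma}\label{norm}
If $f\in H(Q)$ and $q(f)=0$, then $f=0$.
\end{lemma}

\begin{proof}
Suppose $f\ne0$, and choose $m$ with $m!>D^{nm}$. Put $B'=B_2\times\dots\times B_n$, and let $\Omega\subset B_1\times B'$ be the set where the density of $\s_f$ is positive. Two applications of Jensen's inequality show that
\[
\Omega^*=\{(y_1,\dots,y_m,z_1,\dots,z_m):(y_a,z_b)\in\Omega\text{ for all }a,b\}
\]
has positive $\s^{nm}$ measure. Since $\s$ is continuous, we can choose cells $Y_a\subset B_1$ and products of cells $Z_b\subset B'$ such that $\Omega^*$ meets $\prod Y_a\times\prod Z_b$ in positive measure, and the $nm$ cells involved are distinct and of one stage. Let $f_{ab}$ be the spectral projection of $f$ corresponding to $Y_a\times Z_b$. Its matrices are submatrices of those of $f$, padded with zeros, so $q(f_{ab})=0$. For each permutation $\pi$ of $\{1,\dots,m\}$ put
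\[
g_\pi=\prod_{a=1}^mf_{a\pi(a)}\in\mathcal A.
\]
By Lemma \ref{algebra}(2), for $t\in\bz$ and large $j$,
\[
\langle U^tg_\pi,g_{\pi'}\rangle
=\iint\prod_a(U^tf_{a\pi(a)})^{[j]}\;\prod_a\overline{f_{a\pi'(a)}^{[j]}}\;du\,d\mu.
\]
The variables belonging to each $Y_a$, and to each $Z_b$, occur in exactly one factor of each product. So the inner integral is a product over the cycles of $\pi'^{-1}\pi$. A cycle of length $\ell$ contributes $\tr(A_1A_2^*\cdots A_{2\ell-1}A_{2\ell}^*)$, where each $A_i$ is one of the matrices $M_j(U^tf_{ab})$ or $M_jf_{ab}$.

If $\ell\ge2$, this trace has modulus at most $\|A_1\|_\op\prod_{i>1}\|A_i\|_\HS$. By \eqref{hs} and H\"older's inequality, letting $j\to\infty$ gives $\langle U^tg_\pi,g_{\pi'}\rangle=0$ whenever $\pi\ne\pi'$. If $\pi=\pi'$, all cycles have length one, and Lemma \ref{algebra}(3) gives
\[
\langle U^tg_\pi,g_\pi\rangle=\prod_a\langle U^tf_{a\pi(a)},f_{a\pi(a)}\rangle.
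\]
Thus the $g_\pi$ generate $m!$ orthogonal cyclic spaces, and $\s_{g_\pi}$ is the convolution of the measures $\s_{f_{a\pi(a)}}$. This convolution lives on the box $\prod Y_a\times\prod Z_b$, and its density there is positive on $\Omega^*$, whatever $\pi$ is. The multiplicity is therefore at least $m!$ on a set of positive $\s_{a,b}$ measure, for some $a,b$ with $a+b=nm$. This is a contradiction.
\end{proof}

\begin{lemma}\label{rank}
For $f\in H(Q)$ and $\eps>0$ there is an integer $R$ such that
\[
\limsup_{j\to\infty}\int\min_{\operatorname{rank}A\le R}\|M_jf-A\|_\HS^2\,d\mu<\eps.
\]
\end{lemma}

\begin{proof}
Assume $\|f\|_2=1$. Fix an even $\ell\ge2$ and a large $j$. Write $M=M_jf$, let $s_i=s_i(x)$ be its singular values, and put
\[
L=(I-MM^*)^\ell M.
\]
By Lemma \ref{algebra}(2), each entry of $L$ belongs to $\mathcal A$ and has the same value of $\deg_j$ as the corresponding entry of $M$. Let $g$ be the sum of the entries of $L$, and let $h=h_{\ell,j}$ be the projection of $g$ onto $H(Q)$. Entries in different positions are orthogonal, so
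\begin{equation}\label{hbounds}
\|h\|_2^2\le\int\sum_is_i^2(1-s_i^2)^{2\ell}\,d\mu,\qquad
\langle h,f\rangle=\int\sum_is_i^2(1-s_i^2)^\ell\,d\mu.
\end{equation}
We claim that
\begin{equation}\label{qbound}
q(h)^4\le\int\|L\|_{(4)}^4\,d\mu=\int\sum_is_i^4(1-s_i^2)^{4\ell}\,d\mu.
\end{equation}

Let $j'>j$ and apply $(\cdot)^{[j']}$ to the entries of $L$. By Lemma \ref{algebra}(2),
\[
\int\|L\|_{(4)}^4\,d\mu=\iint\|L^{[j']}(x,u)\|_{(4)}^4\,du\,d\mu.
\]
For a matrix-valued Laurent polynomial $A(v)=\sum A_kv^k$, Jensen's inequality gives
\[
\int\|A(v)\|_{(4)}^4\,dv=\int\|A(v)A(v)^*\|_\HS^2\,dv\ge\Big\|\sum_kA_kA_k^*\Big\|_\HS^2.
\]
The right side is $\|\cdot\|_{(4)}^4$ of the block row formed by the $A_k$. Using $A^*A$ gives the same inequality for the block column. Now write $u=(v,v')$, where $v$ consists of the variables of the cells in $B_1$. Apply the first inequality in $v'$ and then the second in $v$. We find that $\int\|L^{[j']}(x,u)\|_{(4)}^4\,du$ is at least $\|\cdot\|_{(4)}^4$ of the block matrix of coefficients of $L^{[j']}$, whose block rows are indexed by monomials in $v$ and block columns by monomials in $v'$.

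This block matrix contains as a submatrix the matrix $L'$ with entries $g_{j',k}$, $k\in\deg_{j'}(Q)$, arranged as in $M_{j'}h$. To see this, for a $j'$-cell $i\subset B_1$ take the block row of $v_i^{\epsilon_1}$, and within it the row of the $j$-cell containing $i$. Select the columns in the same way. It follows that
\[
\int\|L'\|_\op^4\,d\mu\le\int\|L\|_{(4)}^4\,d\mu.
\]
Finally, $\int\|L'-M_{j'}h\|_\HS^2\,d\mu=\s_g(Q_{j'}\setminus Q)$, where $Q_{j'}=\deg_{j'}^{-1}(\deg_{j'}Q)$. The sets $Q_{j'}$ decrease to $Q$, because the cells eventually separate the basis elements occurring in any given element of $\Gamma$. Letting $j'\to\infty$ proves \eqref{qbound}.

Keep $\ell$ fixed and let $j\to\infty$. By \eqref{hs}, the set where $\sum s_i^2>3/2$ contributes $o(1)$ to the integrals in \eqref{hbounds} and \eqref{qbound}. For $0\le y\le3/2$ we have $|1-y|\le1$ and $y(1-y)^{4\ell}\le1/(4\ell)$. Hence for all large $j$,
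\[
\|h_{\ell,j}\|_2\le2,\qquad q(h_{\ell,j})^4\le1/\ell.
\]
Put $c_\ell=\limsup_j\langle h_{\ell,j},f\rangle\ge0$. Choose $h_\ell=h_{\ell,j(\ell)}$ satisfying these two bounds and $\langle h_\ell,f\rangle\ge c_\ell-1/\ell$. The seminorm $q$ vanishes at every weak limit point of $(h_\ell)$. By Lemma \ref{norm}, $h_\ell\to0$ weakly, so $c_\ell\to0$.

If $s_i^2\le1/(2\ell)$, then $(1-s_i^2)^\ell\ge1/2$. Since $\ell$ is even, \eqref{hbounds} shows that the sum of these $s_i^2$ has integral at most $2c_\ell+o(1)$. Where $\sum s_i^2\le3/2$, there are at most $3\ell$ other singular values. Take $R=3\ell$ with $2c_\ell<\eps$.
\end{proof}

\begin{lemma}\label{extension}
Let $Q$ be a box, $f\in H(Q)$ and $\eps>0$. There is an ergodic extension of $T$ in which $f$ is within $\eps$, in $L^2$, of a polynomial in elements of $H(\Lambda)$ and their conjugates.
\end{lemma}

\begin{proof}
This is immediate for $n=1$, so let $n\ge2$. We may assume that $T$ is a homeomorphism of a compact metric space. Apply Lemma \ref{rank} with each of the $n$ indices as the row index. Project each index of $F_j(x)$ onto the span of the corresponding first $R$ singular vectors $v_{r,1}(x),\dots,v_{r,R}(x)$, chosen measurably and taken to be zero if the dimension is too small. The total error is at most the sum of the $n$ separate errors. Thus, for a fixed large $R$ and all large $j$, the tensor $F_j$ is within $\eps/2$ in $L^2(\mu;\HS)$ of
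\[
\sum_{\mathbf m\in\{1,\dots,R\}^n}c_{\mathbf m}(x)\,v_{1,m_1}(x)\otimes\dots\otimes v_{n,m_n}(x),
\]
where $|c(x)|\le\|F_j(x)\|_\HS$. Define
\[
\xi_{r,m}(x,t)=\sum_iv_{r,m}(x)_i\,e(\epsilon_rt\theta_{j,i}),\qquad
P(c,\xi)=\sum_{\mathbf m}c_{\mathbf m}\prod_r\xi_{r,m_r}.
\]
By \eqref{design} and \eqref{shadow}, for large $j$ we have
\begin{equation}\label{approx}
\|f(T^tx)-P(c(x),\xi(x,t))\|_{L^2(\mu\times w_j)}\le\eps.
\end{equation}

Let $\nu_j$ be the law of $\big(T^tx,\,c(x),\,(\xi(x,t+t'))_{t'\in\bz}\big)$ under $\mu\times w_j$. Its first marginal is $\mu$, and the other coordinates have bounded second moments. So a subsequence converges weakly to a probability $\nu$. Since $w_j$ is asymptotically shift-invariant, $\nu$ is invariant under $T\times\mathrm{id}\times\mathrm{shift}$. The bound \eqref{approx} passes to $\nu$, by lower semicontinuity after approximating $f$ in $L^2(\mu)$ by continuous functions.

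For a trigonometric polynomial $p(\theta)=\sum p_{t'}e(t'\theta)$, formula \eqref{design} gives
\[
\int\Big|\sum_{t'}p_{t'}\,\xi_{r,m}(t')\Big|^2d\nu_j\le\max_i|p(\epsilon_r\theta_{j,i})|^2.
\]
Under $\nu$ the left side is therefore at most $\max_{\epsilon_r\Lambda}|p|^2$. Hence the spectral measure of $\xi_{r,m}(0)$ under $\nu$ is carried by $\epsilon_r\Lambda$.

In almost every ergodic component of $\nu$, the first marginal is $\mu$, the vector $c$ is constant, and $\xi_{r,m}(0)\in H(\epsilon_r\Lambda)$. The last assertion holds because the spectral measures in the components average to the one under $\nu$. Some such component satisfies $\|f-P(c,\xi(0))\|_2\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{recon}]
Apply Lemma \ref{extension} to a countable dense set of functions in each $H(Q)$, with $\eps\to0$. Form the relatively independent product of all these extensions over $X$, and take a typical ergodic component. We obtain an ergodic extension of $T$ in which $X$ is measurable with respect to $H(\Lambda)$.

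In this extension write $H(\Lambda)=V\oplus V'\oplus V''$. Here the spectral type of $V$ is absolutely continuous with respect to $\s$, that of $V'$ is continuous and singular to $\s$, and that of $V''$ is discrete. By Proposition \ref{gauss}, $V\oplus V'$ generates the weakly mixing system $G(V)\times G(V')$. This is independent of the discrete spectrum factor generated by $V''$. So $H(\Lambda)$ generates a product $G(V)\times Y$, where $Y$ is generated by $V'\oplus V''$.

Choose disjoint $\s$-compact sets $E_0,E_1\subset\Lambda$, with $E_0$ carrying $\s$ and $E_1$ carrying the spectral type of $V'\oplus V''$. The spectral types of $X$ and $G(V)$ are carried by the group $\langle E_0\rangle$. That of the mean-zero space $L^2_0(Y)$ is carried by $\langle E_1\rangle\setminus\{0\}$. By independence, the spectral type of $L^2(G(V))\otimes L^2_0(Y)$ gives no mass to $\langle E_0\rangle$. This space is thus orthogonal to $L^2(X)$, and $T$ is a factor of $G(V)$. Replace $V$ by the cover of this factor and apply Lemma \ref{cover}(2).
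\end{proof}

\section{Counting Isomorphism Classes}\label{count}

\begin{proof}[Proof of Theorem \ref{class}]
(1) If $K$ and $K'$ have the same trace distribution, then $T_K$ and $T_{K'}$ are spectrally isomorphic by \eqref{multK}.

Conversely, let $T$ be spectrally isomorphic to $T_K$. Then $T$ is ergodic and satisfies the hypotheses of Theorem \ref{recon} with $D=d$. So $T\cong G(V)/K'$. Decomposing $V$ into isotypic components for $K'$, we can write
\[
V=\int^\oplus\bigoplus_{\pi\in\widehat{K'}}\pi^{\oplus m_\pi(\theta)}\,d\s(\theta).
\]
Compare \eqref{mult} and \eqref{multK} for $a=b=1$. With $c=\int_K|\tr g|^2dg\in[1,\infty)$, this gives
\[
\sum_\pi m_\pi(\theta)m_\pi(\phi)=c\qquad\text{for $\s^2$-almost every }(\theta,\phi).
\]
For a set $A$ of positive $\s$ measure, let $m_A$ be the average of $(m_\pi)_\pi$ over $A$. By Tonelli's theorem, $\langle m_A,m_{A'}\rangle=c$ for all such $A,A'$, including $A=A'$. Hence $\|m_A-m_{A'}\|^2=0$. So the $m_\pi$ are almost everywhere constant and $\sum m_\pi^2=c$. It follows that $V=L^2(\s)\otimes\bc^{d'}$ for a finite $d'$, with $K'\subset U(d')$, and that $T\cong T_{K'}$.

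By \eqref{multK}, the trace distributions of $K$ and $K'$ have the same moments. They have compact support, so they are equal. The largest modulus of a point in the support is the dimension, so $d'=d$.

(2) Conjugate groups clearly give isomorphic transformations. For the converse, note first that the cover of $T_K$ is all of $L^2(\s)\otimes\bc^d$. Indeed, if $A,A'$ are disjoint sets of positive measure and $(e_i)$ is the standard basis, then $\sum_i(1_A\otimes e_i)\overline{(1_{A'}\otimes e_i)}$ is $K$-invariant, and its slices include $1_A\otimes\bc^d$.

By Lemma \ref{cover}(1), an isomorphism from $T_K$ to $T_{K'}$ is induced by a unitary $W$ commuting with multiplication by $e(\theta)$. Such a unitary is a measurable field of matrices $W_\theta\in U(d)$. The relatively independent self-joining over $T_K$ is the Haar average of the graphs of the elements of $K$, and similarly for $K'$. Uniqueness of the ergodic decomposition gives $WKW^{-1}=K'$. Applying this to a countable dense subset of $K$, we obtain $W_\theta KW_\theta^{-1}=K'$ for almost every $\theta$.
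\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{exist} we may take $\s$ Rajchman, so that every $T_K$ is mixing. Choose a prime $p\equiv1\pmod n$. Consider pairs $(K,\chi)$, where $K$ is a group of order $np$ and $\chi$ is a homomorphism from $K$ onto the group $C_n$ of $n$th roots of unity. Embed $K$ in $U(np+1)$ by the sum of its regular representation and $\chi$. The trace is $np+1$ at the identity and $\chi(g)$ at every other element $g$. So all such pairs give the same trace distribution.

Let $K'\subset U(np+1)$ be any closed subgroup with this trace distribution. Only the identity has trace $np+1$, so the identity has Haar measure $1/(np)$, and $|K'|=np$. Subtract the regular character from the trace. The result is a virtual character $\chi'$ with $\chi'(1)=1$ whose values are equidistributed on $C_n$. It has norm one, so it is a one-dimensional character. Thus $K'$ arises from the pair $(K',\chi')$.

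Two of these subgroups are conjugate exactly when the pairs are isomorphic, since a representation is determined by its character. As $p$ and $n$ are coprime, each pair is a semidirect product $(\bz/p)\rtimes C_n$ with its projection to $C_n$. Its isomorphism class determines, and is determined by, the action $C_n\to(\bz/p)^\times$. There are $\gcd(n,p-1)=n$ such homomorphisms. By Theorem \ref{class}, $\mathcal N(T_K)=n$.
\end{proof}

\begin{rem}
A smaller example with $\mathcal N(T_K)=2$ is the quaternion group in $U(2)$. A subgroup with the same trace distribution has order eight and acts irreducibly, so it is the quaternion group or the dihedral group. Also, if $K$ is the regular representation of a group of order $N$, then $\mathcal N(T_K)$ is the number of groups of order $N$.
\end{rem}

\section{Infinite Measure}\label{infsec}

In infinite measure many translates of a set of finite measure can be nearly disjoint. We use this to find unitaries that commute with $U_T$ and approximately send given indicator functions to multiples of indicator functions. They are built from flat polynomials with coefficients $0$ and $1$.

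\subsection{Flat Polynomials}
The existence of such polynomials is asserted in \cite{eA22}. We do not use that paper, and we need a further property, so we give a proof by the method of \cite{OA26b}. It relies on the following packing lemma.

\begin{lemma}[{\cite[Lemma 3.1]{OA26a}, restated in \cite{OA26b}}]\label{pack}
Let $k_1,\dots,k_r\in\bz^d\setminus\{0\}$ be pairwise nonparallel, $r\ge2$, and let $\lambda_i>0$ satisfy $2\sum\lambda_i<1$. There are $J\ge1$ and $\alpha_1,\dots,\alpha_J\in\bt^d$ such that the $2rJ$ closed arcs with centers $\pm k_i\cdot\alpha_h$ and lengths $\lambda_i/J$ are pairwise disjoint.
\end{lemma}

For a finite set $B\subset\bz$ put $P_B(\theta)=|B|^{-1/2}\sum_{b\in B}e(b\theta)$.

\begin{lemma}\label{flat}
For every $\eps>0$ there is a finite $B\subset\bz$ with $|B|\ge4$ such that $\||P_B|-1\|_{L^2(\bt)}<\eps$, and $|\sum_{b\in B}e(b\theta)|\le|B|/2$ whenever $\|\theta\|\ge\eps$.
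\end{lemma}

\begin{proof}
For $\chi\in C_c^\infty(\br)$, completing the square gives
\begin{equation}\label{chirp}
\Big|\int\chi(y)e(\beta y^2/2-\xi y)\,dy\Big|=|\beta|^{-1/2}|\chi_\beta(\xi/\beta)|,
\end{equation}
where $\widehat{\chi_\beta}(s)=\widehat\chi(s)e(-s^2/(2\beta))$. Here $\chi_\beta\to\chi$ in the Schwartz space as $|\beta|\to\infty$. Taking $\chi$ supported in $(-1/2,1/2)$ and close to $1$ in $L^2$ on that interval, we see the following. As $|\beta|\to\infty$, the function $e(\beta y^2/2)$ on $[-1/2,1/2)$ is within $o(1)$ in $L^2$ of a trigonometric polynomial whose nonzero coefficients all have modulus $|\beta|^{-1/2}$.

Fix a small $p>0$ and put $\eta=p^2$. We first find a set $\Omega\subset\bt^d$ of measure $p$, a vector $v\in\br^d$, and a polynomial $F(z)=2\operatorname{Re}\sum_ic_ie(k_i\cdot z)$ with at least two frequencies $k_i$, pairwise nonparallel, such that
\begin{equation}\label{balanced}
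\|1_\Omega-p-F\|_2<\eta/2,\qquad|c_i|^2=p\,|k_i\cdot v|>0.
\end{equation}
Begin with $\Omega_0=\{z:z_0+a\sum_{l=1}^{d_0}\cos2\pi z_l\in[0,p)\bmod1\}$. Choose $m_0$ so that the frequencies $|m|>m_0$ carry very little of the $L^2$ norm of $1_{[0,p)}$. For small $a>0$, the coefficient of $e(y)$ in $e(ma\cos2\pi y)$ is nonzero for all $0<|m|\le m_0$. As $d_0\to\infty$, the frequencies of $\prod_le(ma\cos2\pi z_l)$ with no coordinate equal to $1$ therefore carry a vanishing share of its norm. So $1_{\Omega_0}-p$ is within $\eta/4$ of a polynomial $2\operatorname{Re}\sum_{i\le r}c_i^0e(k_i^0\cdot z)$, where $r\ge2$, $c_i^0\ne0$, and the $k_i^0$ are primitive and pairwise nonparallel.

Choose $v_0$ with all $k_i^0\cdot v_0\ne0$. For $l\le r$ choose $b_l^0$ orthogonal to $k_l^0$ and to no other $k_i^0$, and put $b_l=b_l^0+\tau t_lk_l^0$. For suitable $t_l>0$, as $\tau\downarrow0$,
\[
\prod_l|k_i^0\cdot b_l|=(1+o(1))\,\tau|c_i^0|^2/|k_i^0\cdot v_0|\qquad(1\le i\le r).
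\]
Let $\Omega=\{(z,y):z+\frac\beta2\sum_ly_l^2b_l\in\Omega_0\}$, with $y\in[-1/2,1/2)^r$. This substitution multiplies the $i$th term by $\prod_le(\beta(k_i^0\cdot b_l)y_l^2/2)$. Approximate each factor as above, taking first $\tau$ small and then $\beta$ large. The new frequencies have the form $(k_i^0,\cdot)$, so they are pairwise nonparallel. Their coefficients have squared modulus $(1+o(1))|k_i^0\cdot v_0|/(\tau\beta^r)$. After correcting them by factors $1+o(1)$, we obtain \eqref{balanced} with $v=(v_0,0)/(p\tau\beta^r)$.

Since $\|1_\Omega-p\|_2^2=p(1-p)$, we have $2\sum|k_i\cdot v|=\|F\|_2^2/p<1$. Apply Lemma \ref{pack} with $\lambda_i=|k_i\cdot v|$. Divide $\{0,\dots,N-1\}$, where $N=JL$, into $J$ intervals of $L$ integers, with midpoints $m_h$. For $t$ in the $h$th interval set
\[
z_t=z+t\alpha_h+\frac{(t-m_h)^2}{2N}\,v,\qquad y_t=\chi\Big(\frac{t-m_h}L\Big)F(z_t).
\]
Here $0\le\chi\le1$ is smooth, supported in $(-1/2,1/2)$, and sufficiently close to $1$ in $L^2$ on that interval. Put $B=\{0\le t<N:z_t\in\Omega\}$. For large $L$, averaging over $z$ yields a choice with
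\begin{equation}\label{l2}
\sum_{t<N}|1_B(t)-p-y_t|^2\le\eta^2N.
\end{equation}
By Poisson summation and \eqref{chirp}, the contribution of $\pm k_i$ and the $h$th interval to $\sum y_te(-t\theta)$ has modulus at most $\sqrt{pN}(1_I(\theta)+o(1))$. Here $I$ is the corresponding arc of Lemma \ref{pack}, and the error is uniform in $\theta$ and $z$ as $L\to\infty$. The arcs are disjoint, so
\[
\sup_\theta\Big|\sum_ty_te(-t\theta)\Big|\le(1+o(1))\sqrt{pN}.
\]
Together with \eqref{l2}, this gives $|\sum_{t<N}(1_B(t)-p)e(t\theta)|\le2\eta N$ for all $\theta$ when $L$ is large. At $\theta=0$ we get $\big||B|-pN\big|\le2\eta N$. For $\|\theta\|\ge\eps$ we get $|\sum_Be(b\theta)|\le3\eta N\le|B|/2$.

Finally, $P_B$ is the sum of a function bounded by $1+O(p)$ and a function of $L^2$ norm $O(\sqrt p)$. Since $\|P_B\|_2=1$,
\[
\||P_B|-1\|_2^2\le\||P_B|^2-1\|_1=2\int(|P_B|^2-1)_+=O(\sqrt p).\qedhere
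\]
\end{proof}

\subsection{Changing the Transformation but Not Its Spectrum}

\begin{proof}[Proof of Theorem \ref{infinite}]
Give the unitary group of $L^2(X,\mu)$ the strong topology. The Koopman operators of $\mu$-preserving transformations form a closed subgroup, in which the ergodic ones form a $G_\delta$ set \cite{CK79}. Hence
\[
\mathcal Z=\{W\text{ unitary}:WU_TW^{-1}=U_{S_W}\text{ for some ergodic }S_W\}
\]
is a nonempty Polish space, on which $W\mapsto S_W$ is continuous. If $T$ is rank-one, we also require $S_W$ to be rank-one. This is again a $G_\delta$ condition, because it is an open condition that the levels of some Rokhlin column approximate given sets to within a given error.

For a nonzero Laurent polynomial $R$ with nonnegative integer coefficients, and a set $A$ with $0<\mu(A)<\infty$, put
\[
\Delta(S,R,A)=\inf_{\mu(E)<\infty}\frac{\|1_A-R(U_S)1_E\|_1}{\mu(A)}.
\]
This is upper semicontinuous in $S$. Fix an ergodic $S_0$ and a dense sequence $(A_i)$ of sets of finite positive measure. Let $\mathcal O_k$ be the set of $W\in\mathcal Z$ for which some $R$ satisfies:
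\begin{enumerate}
\item[(a)] $|R(e(\theta))|\le R(1)/2$ whenever $\|\theta\|\ge1/k$;
\item[(b)] $\Delta(S_0,R,A_1)\ge1/4$;
\item[(c)] $\Delta(S_W,R,A_i)<1/k$ for all $i\le k$.
\end{enumerate}
The set $\mathcal O_k$ is open. We show that it is dense.

Fix $W\in\mathcal Z$ and write $S=S_W$. Take disjoint sets $E_1,\dots,E_s$ of finite positive measure such that each of $A_1,\dots,A_k$ is a union of some of them. Simple functions are dense in $L^2$, so it suffices to find a unitary $Y$ that moves each $1_{E_i}$ arbitrarily little and satisfies $YW\in\mathcal O_k$.

Let $0<\eta<1/(2k)$. Choose $B'$ by Lemma \ref{flat} with $\eps=\eta$, and then $B$ with $\eps=\eta/\sqrt{|B'|}$. Put
\[
R(z)=\sum_{b\in B}z^{mb}\sum_{b'\in B'}z^{(m+1)b'},\qquad r=R(1).
\]
If $\|\theta\|\ge1/k$, then $\|m\theta\|$ or $\|(m+1)\theta\|$ is at least $1/(2k)$. So (a) holds for every $m$.

The operators $U_S$ and $U_{S_0}$ have no eigenvectors in $L^2$. By Wiener's lemma there is a sequence of $m\to\infty$ along which, for every $l\ne0$, the Fourier coefficients at $ml$ and $(m+1)l$ of finitely many given spectral measures tend to zero. We use this for $1_{A_1}$ under $S_0$ and for the $1_{E_i}$ under $S$.

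Suppose (b) fails, with witness $E$. Put $g=\sum_{b'}U_{S_0}^{(m+1)b'}1_E\le|B'|$ and $a=\sum_bU_{S_0}^{-mb}1_{A_1}$. Then $|B|\int g\le\frac54\mu(A_1)$, and
\[
\tfrac34\mu(A_1)\le\int ga\le\int g+|B'|\int a(a-1)\le\tfrac5{16}\mu(A_1)+o(1).
\]
So (b) holds for large $m$ in the sequence.

Along the sequence, the images of $\s_{1_{E_i}}$ under multiplication by $m$ and by $m+1$ tend weakly to a multiple of Lebesgue measure. Since $|P_{B'}|\le\sqrt{|B'|}$, for large $m$ the function $r^{-1/2}|R(e(\theta))|-1$ has norm $O(\eta)$ in each $L^2(\s_{1_{E_i}})$. Here and below the constants depend only on the $E_i$. Fix such an $m$. The operator $V=(R/|R|)(U_S)$ is unitary and commutes with $U_S$, and the functions $g_i=R(U_S)1_{E_i}$ satisfy
\[
\|g_i-\sqrt r\,V1_{E_i}\|_2=O(\eta\sqrt r).
\]
Their sum $g$ has nonnegative integer values, with $\int g=r\sum\mu(E_i)$ and $\int g^2\le r\sum\mu(E_i)+O(\eta r)$. Hence
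\[
\int_{\{g\ge2\}}g^2\le2\int g(g-1)=O(\eta r).
\]
Adjusting the sets $\{g_i=g=1\}$ slightly, we get disjoint sets $E_i'$ of measure exactly $r\mu(E_i)$ such that $\|g_i-1_{E_i'}\|_1$ and $\|g_i-1_{E_i'}\|_2^2$ are $O(\eta r)$.

Choose an invertible $\Phi:X\to X$ that multiplies $\mu$ by $r$ and maps each $E_i$ onto $E_i'$. Define $Yf=\sqrt r\,(Vf)\circ\Phi$. Then $Y$ is unitary, $\|Y1_{E_i}-1_{E_i}\|_2=O(\sqrt\eta)$, and $YU_SY^{-1}=U_{S'}$ with $S'=\Phi^{-1}S\Phi$. Thus $YW\in\mathcal Z$. Moreover,
\[
R(U_{S'})1_{\Phi^{-1}E_i}=g_i\circ\Phi
\]
is within $O(\eta)$ of $1_{E_i}$ in $L^1$. So (c) holds for small $\eta$, and $\mathcal O_k$ is dense.

Now let $W\in\bigcap_k\mathcal O_k$, with witnesses $R_k$. Then $\Delta(S_W,R_k,A)\to0$ for every $A$ of finite positive measure. This property is an isomorphism invariant, and by (b) it fails for $S_0$. So $S_W\not\cong S_0$.

Next, suppose $\psi\circ S_W=e(\theta)\psi$ with $|\psi|=1$. Choose $A$ with $|\int_A\psi|\ge0.9\,\mu(A)$. For large $k$ there is a set $E$ with $\|1_A-R_k(U_{S_W})1_E\|_1\le0.1\,\mu(A)$. Integrating against $\psi$ and against $1$ gives
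\[
|R_k(e(\theta))|\,\mu(E)\ge0.8\,\mu(A),\qquad R_k(1)\,\mu(E)\le1.1\,\mu(A).
\]
By (a), $\|\theta\|<1/k$ for all large $k$. Thus $\theta=0$, and $S_W$ is weakly mixing.

We have shown that $S_W$ is weakly mixing for a comeager set of $W$, and that each class of the relation $S_W\cong S_{W'}$ is meager in $\mathcal Z$. This relation is analytic, so it is meager in $\mathcal Z^2$ by the Kuratowski--Ulam theorem. Mycielski's theorem \cite[Theorems 8.41 and 19.1]{Ke95} now gives a Cantor set of $W$ for which the $S_W$ are weakly mixing and pairwise non-isomorphic.
\end{proof}

\subsection{Observations and Questions}
\begin{itemize}
\item Theorem \ref{main} gives every finite value of $\mathcal N(T)$. We have not determined whether $\aleph_0$ occurs.
\item Theorem \ref{infinite} shows that no infinite rank-one transformation is determined by its spectrum. Is there a weakly mixing rank-one transformation of a probability space with $\mathcal N(T)$ finite?
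\item Some growth condition is needed in Theorem \ref{recon}. For $V=L^2(\s_{2,0})$, the system $G(V)$ has a function of spectral type $\s_{2,0}$ that is Gaussian. No nonzero function of that spectral type in a Gaussian system over $\s$ is Gaussian, since it lies in the second chaos. Is every ergodic transformation with spectral type absolutely continuous with respect to $\sum2^{-a-b}\s_{a,b}$ a factor of some Gaussian system with the same property?
\end{itemize}

\end{document}
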